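\documentclass[centertags]{article}
\usepackage{amsmath,amssymb,latexsym,theorem}

{\theorembodyfont{\slshape}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}}
{\theorembodyfont{\rmfamily}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}}

\newcommand{\proof}{{\bf Proof:\ }}
\newcommand{\Endproof}{\hspace*{\fill} $\Box$ \vspace{1ex}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQb}{\bar{\QQ}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Gal}{\mathop{\rm Gal}\nolimits}
\newcommand{\Gr}{\mathop{\rm Gr}\nolimits}

\title{Grafting, wild ramification, and the Galois orbits of plane trees}
\author{Claude}
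\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the largest Galois orbit of plane trees with at most $d$ edges
has size exponential in $d$. This is the largest possible order of growth,
since there are only $4^{d+o(d)}$ such trees. Moreover, for every $\epsilon>0$,
at least $(4-\epsilon)^d$ of them have an exponentially large orbit and
alternating or symmetric monodromy. The orbits come from wild inertia at one
fixed prime, acting on Belyi maps with bad reduction.
\end{abstract}

\section*{Introduction}

\subsection*{Galois orbits of plane trees}

Let $\A=(A_1,\ldots,A_r)$ be a tuple of nonzero integers with sum zero. Bouw,
Wewers and Zapponi \cite{BWZ} study {\sl Belyi maps of type $\A$}. These are
rational functions with zeros and poles of orders $A_i$ and just one further
ramification point. Reducing them modulo a prime larger than the degree gives
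the differential forms which govern the local lifting problem. The maps
themselves are classified by weighted plane trees. Ordinary plane trees
correspond to polynomials with at most two critical values.

Much has since been learned about the existence questions behind \cite{BWZ}:
see \cite{OW}, \cite{Pop}, \cite{KR} for lifting, and \cite{SWZ} for covers of
prime degree with given ramification. We are concerned with the basic
arithmetic question about these Belyi maps: how large are their fields of
moduli?

The degree of the field of moduli of a tree is the size of its orbit under
$\Gal(\QQb/\QQ)$. For a tree with $d$ edges it is at most $4^d$. In computed
examples the trees with given valencies tend to form a single orbit, unless
some special structure separates them (see \cite{LZ}, Chapter 2, and
\cite{PZ}). One therefore expects exponentially large orbits.

Lenstra proved that the Galois action on trees is faithful (see
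\cite{Schneps}), so the orbits are unbounded. Explicit lower bounds have been
obtained from bad reduction by Zapponi \cite{Z1}, \cite{Z2} and Kochetkov
\cite{Ko}. Wewers \cite{W} treated general three point covers at primes which
divide the order of the monodromy group exactly once; there the field of
moduli is at most tamely ramified. We know of no earlier exponential lower
bound for trees, or for dessins of genus zero. We prove the following.

\vspace{2ex}\noindent
{\bf Theorem}\hspace{0.5em}{\sl
For all large $d$ there is a plane tree with at most $d$ edges whose Galois
orbit has at least $1.047^d$ elements.

For every $\epsilon\in(0,1)$ there is a constant $c>1$ such that, for all
large $d$, at least $(4-\epsilon)^d$ plane trees with at most $d$ edges have a
Galois orbit with at least $c^d$ elements.}
\vspace{2ex}

Sharper statements are given in Theorems \ref{thm1} and \ref{thm2}. The trees
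have bounded valencies, and those in the second statement have alternating or
symmetric monodromy group. This falls short of the full expectation: we do not
prove that almost every tree has an exponentially large orbit, or that a
typical list of valencies gives a single orbit.

\subsection*{Grafting}

If a polynomial $F$ has bad reduction at $p$, a zero of multiplicity $n$ may be
$p$-adically so remote from the other zeros that $F$ is an $n$th power map on a
large disc around it. We can cut out this disc and insert a different tree with
$n$ edges. We call this {\sl grafting} (Section \ref{grafting}). It is an
instance of the patching method of Harbater \cite{Ha}, in its rigid analytic
form (see \cite{Liu}, \cite{Ra}).

Grafting commutes with the local Galois group. Suppose that we graft different
trees at different zeros, in a pattern with no symmetry. Then a large
permutation action on the {\sl vertices} of one tree turns into a large orbit
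of {\sl trees}. The number of edges does not change in the process.

\subsection*{Wild inertia}

We thus need a tree with many remote zeros, on which the local Galois group
acts through a group of exponential order. In Section \ref{wild} we obtain one
by composing a Belyi map of type $(m,n,-m-n)$ with a Chebyshev polynomial of
degree $k$ and a $p$th power map. The remote zeros are the $p$th roots of $k$
units, and a fixed proportion of these units are independent modulo $p$th
powers.

In Section \ref{many} we use a second Belyi map with bad reduction to enlarge
the supply of trees which can be grafted. This gives the count
$(4-\epsilon)^d$.

\section{Plane trees} \label{trees}

A {\sl Shabat polynomial} is a nonconstant polynomial $F$, over an
algebraically closed field of characteristic zero, whose critical values lie in
$\{0,1\}$. Two of them are {\sl isomorphic} if they differ by an affine
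substitution of the variable. The set $\T_d$ of isomorphism classes of degree
$d$ is the same over $\QQb$ and over any algebraically closed extension. Over
$\CC$, the rule $F\mapsto F^{-1}([0,1])$ identifies $\T_d$ with the set of
bicolored plane trees with $d$ edges (\cite{LZ}, Chapter 2). We call the
elements of $\T_d$ {\sl trees}. The $d+1$ points of $F^{-1}(\{0,1\})$ are the
vertices, and their ramification indices are the valencies.

Bicolored plane trees with a marked edge are counted by the Catalan number
$\frac1{d+1}\binom{2d}{d}$. Hence
\begin{equation} \label{catalan}
  \frac{4^d}{d(d+1)(2d+1)}\leq|\T_d|\leq 4^d.
\end{equation}
The group $\Gal(\QQb/\QQ)$ acts on $\T_d$ through the coefficients. We write
$o(F)$ for the size of the orbit of $F$, which is the degree of its field of
moduli.

\begin{prob}
How large can $o(F)$ be for a tree with at most $d$ edges, and for how many
trees is it large?
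\end{prob}

We give two answers.

\begin{thm} \label{thm1}
Let $k\geq1$ be prime to $5$. There is a tree $F$ with $35k$ edges and all
valencies at most $10$ such that
\[
     o(F)\geq\frac{5^{k-1}}{35k}.
\]
\end{thm}

Since $5^{1/35}>1.047$, the maximum of $o(F)$ over all trees with at most $d$
edges lies between $1.047^d$ and $4^d$ once $d$ is large.

\begin{thm} \label{thm2}
Let $0<\epsilon<1$. There are constants $c>1$ and $V$ such that, for all large
$d$, at least $(4-\epsilon)^d$ trees $F$ with at most $d$ edges have the
following properties:
\begin{itemize}
\item $o(F)\geq c^d$,
\item all valencies of $F$ are at most $V$, and
\item the monodromy group of $F$ is the alternating or symmetric group on the
edges.
\end{itemize}
\end{thm}

These theorems are proved at the end of Sections \ref{wild} and \ref{many},
respectively.

\section{Grafting} \label{grafting}

Fix a prime $p$ and an embedding $\QQb\subset\CC_p$. Let $v$ be the valuation
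of $\CC_p$ with $v(p)=1$, and let $\m$ be the maximal ideal of its valuation
ring. For a rational number $T>0$, consider the following affinoid subsets of
the projective line with coordinate $y$:
\[
   D=\{v(y)\geq -T\},\qquad E=\{v(y)\leq -T\}\cup\{\infty\},\qquad C=D\cap E.
\]
The discs $D$ and $E$ form an admissible covering, and $0,1\in D\setminus C$.
For a polynomial $F$ we write $F_D$ for the finite cover $F^{-1}(D)\to D$, and
similarly $F_E$ and $F_C$. Let $\kappa$ denote the polynomial $z^n$; the
integer $n$ will be clear from the context.

\begin{defn}
Let $F$ be a Shabat polynomial over $\CC_p$.
\begin{itemize}
\item[(a)] A zero $x$ of $F$ of multiplicity $n$ is {\sl $T$-remote} if the
connected component $U_x$ of $F^{-1}(D)$ containing $x$ is isomorphic to
$\kappa_D$, as a cover of $D$.
\item[(b)] If $F$ has degree $n$, we call $F$ {\sl $T$-standard} if
$F_E\cong\kappa_E$.
\end{itemize}
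\end{defn}

Both conditions can be checked from the position of the zeros.

\begin{lem} \label{criterion}
Let $F$ be a Shabat polynomial over $\CC_p$. Let $n$ be prime to $p$, and let
$\rho\in\QQ$.
\begin{itemize}
\item[(i)] Suppose that the expansion of $F$ at $x$ begins with
$\gamma(z-x)^n$, and that $v(x'-x)\leq\rho$ for every zero $x'\neq x$. If
$v(\gamma)+n\rho<-T$, then $x$ is $T$-remote.
\item[(ii)] Suppose that $F$ has leading term $\gamma z^n$, and that
$v(x)\geq\rho$ for every zero $x$. If $v(\gamma)+n\rho>-T$, then $F$ is
$T$-standard.
\item[(iii)] If $\deg F<p$, then $F$ is $T$-standard for every $T>0$.
\end{itemize}
\end{lem}

\proof
(i) Choose $\beta$ with $v(\beta)=\rho$. Then $F=\gamma(z-x)^n(1+h)$, where $h$
is a polynomial in $(z-x)/\beta$ with integral coefficients and no constant
term. As $p\nmid n$, the series $(1+h)^{1/n}$ has integral coefficients too. So
$u=(z-x)(1+h)^{1/n}$ is a coordinate on the open disc $B=\{v(z-x)>\rho\}$, with
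$v(u)=v(z-x)$ and $F=\gamma u^n$.

Put $\rho'=(-T-v(\gamma))/n$. By hypothesis $\rho'>\rho$. Therefore
$B\cap F^{-1}(D)$ is the closed disc $v(u)\geq\rho'$, and this is isomorphic to
$\kappa_D$. It is a connected component of $F^{-1}(D)$, because $F^{-1}(D)$
does not meet the annulus $\rho<v(z-x)<\rho'$.

(ii) If $v(z)\geq\rho$ then $v(F(z))>-T$. Hence $F^{-1}(E)$ lies in the open
disc $\{v(z)<\rho\}\cup\{\infty\}$. Let $x_1,\ldots,x_n$ be the zeros of $F$.
On this disc $u=z\prod_i(1-x_i/z)^{1/n}$ is a coordinate with a simple pole at
$\infty$, and $v(u)=v(z)$, $F=\gamma u^n$. Since $(-T-v(\gamma))/n<\rho$, we
get $F_E\cong\kappa_E$.

(iii) This is the classical good reduction of covers of degree less than $p$.
Here is a direct argument. Let $n=\deg F$. If $F$ has only one zero then
$F\cong\kappa$. Otherwise we may choose the variable so that all zeros are
integral and $0$, $1$ are among them. Write $F=\gamma F_1$ with $F_1$ monic.
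The roots of $F_1'$ are integral, since $p\nmid n$.

Suppose that $v(\gamma)<0$. Then the critical values of $F_1$ lie in $\m$, so
every root of $\bar F_1'$ is a root of the reduction $\bar F_1$. But $\bar F_1$
has at least two distinct roots, all of multiplicity less than $p$. They
account for at most $n-2$ of the $n-1$ roots of $\bar F_1'$, a contradiction.
So $v(\gamma)\geq0$, and (ii) applies with $\rho=0$.
\Endproof

Now let $F$ be a Shabat polynomial of degree $d$, and let $X$ be a set of
$T$-remote zeros of $F$, all of multiplicity $n$. Let $\G\subset\T_n$ be a set
of $T$-standard trees. A {\sl pattern} is a map $f:X\to\G$.

Given a pattern $f$, choose a polynomial $P_x$ in the class $f(x)$, for each
$x\in X$. The components $U_x$ are pairwise distinct, because each contains
just one zero of $F$. Consider the cover
\[
   Y_D:=\Big(F^{-1}(D)\setminus\bigcup_{x\in X}U_x\Big)\;\sqcup\;
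        \bigsqcup_{x\in X}P_x^{-1}(D)\;\longrightarrow\;D.
\]
Both $U_x$ and $P_x^{-1}(D)$ restrict to $\kappa_C$ over $C$. Choose an
isomorphism between these restrictions, for each $x$. Together with the
identity on the remaining components, this identifies $Y_D|_C$ with $F_C$.
Gluing $Y_D$ to $F_E$ gives a smooth rigid curve $Y$ with a finite map of
degree $d$ to $\PP^1$. By rigid GAGA (coherent analytic sheaves on a projective
variety and their morphisms are algebraic, \cite{FvdP}, \S4.10), both $Y$ and
the map are algebraic.

The map is \'etale outside $\{0,1,\infty\}$. It has only one point above
$\infty$, so $Y$ is connected. Each of $U_x$ and $P_x^{-1}(D)$ has $n+1$ points
above $\{0,1\}$. So $Y$ has $d+1$ such points, and the Riemann--Hurwitz formula
shows that $Y$ has genus zero. We have constructed a tree with $d$ edges.

We call this tree a {\sl graft} with pattern $f$. Let $\Gr(f)\subset\T_d$ be
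the nonempty set of all grafts with pattern $f$. Every valency of a graft is a
valency of $F$ or of some $P_x$.

\begin{prop} \label{graftprop}
With this notation, the following holds.
\begin{itemize}
\item[(i)] A tree belongs to $\Gr(f)$ for at most $d$ patterns $f$.
\item[(ii)] Let $\sigma\in\Gal(\QQb_p/\QQ_p)$ fix the coefficients of $F$, the
set $X$, and every element of $\G$. Then
$\sigma(\Gr(f))=\Gr(f\circ\sigma^{-1})$.
\item[(iii)] If $F$ is $T'$-standard for some $T'\geq T$, then so is every
graft.
\end{itemize}
\end{prop}

\proof
We first note that a $T$-standard tree $P$ is determined by the cover $P_D$.
Indeed, let $P'$ be another one, with $P_D\cong P'_D$. Identify both $P_E$ and
$P'_E$ with $\kappa_E$. The given isomorphism restricts to an automorphism of
the connected Galois cover $\kappa_C$. This is multiplication by an $n$th root
of unity, so it extends over $E$. Gluing and GAGA give $P\cong P'$. Note also
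that $P^{-1}(D)$ is connected, because each of its components maps onto $D$ and
$P^{-1}(C)$ is connected.

Let $G$ be a Shabat polynomial. A presentation of $G$ as a graft with pattern
$f$ yields an isomorphism $\alpha:F_E\to G_E$. For $x\in X$, the component of
$G^{-1}(D)$ which contains $\alpha(U_x\cap F^{-1}(C))$ is isomorphic to
$(P_x)_D$. By the first paragraph, $\alpha$ determines $f$.

The smooth curve $F^{-1}(E)$ is connected, since each component contains the
pole of $F$. So the automorphism group of $F_E$ acts freely on an unramified
fiber, and there are at most $d$ isomorphisms $\alpha$. This proves (i).

The element $\sigma$ in (ii) extends to an isometric automorphism of $\CC_p$.
Base change along it preserves $D$, $E$ and $F$. It takes $U_x$ to
$U_{\sigma(x)}$, and takes $P_x$ to an isomorphic polynomial. So it turns the
construction for $f$ into the construction for $f\circ\sigma^{-1}$. This proves
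(ii). Finally, (iii) holds because grafting does not change the cover over $E$.
\Endproof

\section{Large orbits from wild inertia} \label{wild}

From now on $p$ is odd. Let $K$ be the maximal tamely ramified extension of
$\QQ_p$, and let $W=\Gal(\QQb_p/K)$ be the wild inertia group. The field $K$
contains $\mu_p$, and its value group is $\ZZ_{(p)}$.

We fix positive integers $m,n,k$ and put $a=v(m)$. We assume that
\begin{equation} \label{assumption}
    a\geq1,\qquad p\nmid akn.
\end{equation}
Set
\[
    B(u)=\lambda\,u^m(1-u)^n,\qquad
    \lambda=\frac{(m+n)^{m+n}}{m^mn^n},\qquad u_0=\frac{m}{m+n}.
\]
This is the Belyi map of type $(m,n,-m-n)$. Apart from its zeros, its only
critical point is $u_0$, which has ramification index $2$ and satisfies
$B(u_0)=1$. We have $v(\lambda)=-am$ and $v(u_0)=a$.

Choose $b\in K$ with $4b^k=u_0$. Then $v(b)=a/k$. Let $R\in\ZZ[b][w]$ be the
monic polynomial of degree $k$ defined by
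\begin{equation} \label{chebyshev}
     R(\eta+b^2/\eta)=\eta^k+2b^k+b^{2k}/\eta^k.
\end{equation}
Up to affine maps of source and target, $R$ is the $k$th Chebyshev polynomial.
Its critical points are simple and different from $2b$, and its critical values
lie in $\{0,u_0\}$. Moreover $R(2b)=u_0$ and $R\equiv w^k\pmod\m$. We define
\[
      Q(z)=R(z^p+2b),\qquad F=B\circ Q\in K[z].
\]
The critical values of $Q$ lie in $\{0,u_0\}$. So $F$ is a Shabat polynomial of
degree $pk(m+n)$. Its valencies are at most $\max(2m,n)$, since $m\geq p$.

Let $X=Q^{-1}(1)$. To describe this set, note that by Hensel's lemma the
equation $\xi+2b^k+b^{2k}/\xi=1$ has a solution $\xi\in1+p\ZZ_p$. Let
$\eta_0\in1+p\ZZ_p$ be its $k$th root. By \eqref{chebyshev}, the solutions of
$R(w)=1$ are the $k$ elements
\[
     w_\zeta=\eta_0\zeta+\frac{b^2}{\eta_0\zeta}\equiv\zeta\pmod\m,
     \qquad\zeta\in\mu_k.
\]
Therefore $X$ is the disjoint union of the sets
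\begin{equation} \label{fibers}
    X_\zeta=\{x\mid x^p=y_\zeta\},\qquad
    y_\zeta:=w_\zeta-2b=\eta_0\zeta\Big(1-\frac{b}{\eta_0\zeta}\Big)^2\in K.
\end{equation}
The group $W$ acts on each $X_\zeta$ through multiplication by $p$th roots of
unity.

\begin{lem} \label{remote}
Every $x\in X$ is a zero of $F$ of multiplicity $n$. It is $T$-remote provided
that
\begin{equation} \label{depth}
      T<am-\frac{np}{p-1}.
\end{equation}
\end{lem}

\proof
Let $x\in X_\zeta$. Both $x$ and $R'(w_\zeta)\equiv k\zeta^{k-1}$ are units, so
$Q'(x)=px^{p-1}R'(w_\zeta)$ has valuation $1$. The expansion of $F$ at $x$
begins with $\gamma(z-x)^n$, where $\gamma=\lambda(-Q'(x))^n$. Thus
$v(\gamma)=n-am$.

Let $x'\neq x$ be another zero of $F$. If $x'\in X_\zeta$ then
$v(x'-x)=1/(p-1)$. If $x'\in X_{\zeta'}$ with $\zeta'\neq\zeta$, then $x'^p$
and $x^p$ have different residues, so $v(x'-x)=0$. In the remaining case
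$Q(x')=0$. Then $x'\in\m$, and again $v(x'-x)=0$. Now apply Lemma
\ref{criterion} (i) with $\rho=1/(p-1)$.
\Endproof

\begin{lem} \label{kummer}
The image of $W$ in the permutation group of $X$ has order at least
$p^{k/a-1}$.
\end{lem}

\proof
We use a standard fact about principal units:
\begin{equation} \label{powers}
   \text{if $u\in(K^\times)^p$ and $0<v(u-1)<1$, then
   $v(u-1)\in p\,\ZZ_{(p)}$.}
\end{equation}
To see this, write $u=(1+h)^p$; then $v(h)>0$. Since
$u-1\equiv h^p\pmod p$ and $v(u-1)<1$, we have $v(u-1)=p\,v(h)$.

Let $N$ be the largest integer less than $k/a$, and let $Z\subset\mu_k$ be a
subset with $N$ elements. By Kummer theory, it suffices to show that the
$y_\zeta$ with $\zeta\in Z$ are independent in $K^\times/(K^\times)^p$. So let
$j_\zeta\in\{0,\ldots,p-1\}$, for $\zeta\in Z$, be integers which are not all
zero. Put
\[
    U(t)=\prod_{\zeta\in Z}(1-t/\zeta)^{2j_\zeta},\qquad
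    \tau=b/\eta_0,\qquad J=\sum_{\zeta\in Z}j_\zeta.
\]
Every element of $\mu_k$ is a $p$th power in $K$. In view of \eqref{fibers}, we
have to prove that $\eta_0^JU(\tau)$ is not a $p$th power in $K$.

The reduction $\bar U\in\bar\FF_p[t]$ satisfies
\[
     \frac{t\,\bar U'}{\bar U}=-\sum_{i\geq1}s_it^i,\qquad
     s_i=\sum_{\zeta\in Z}2j_\zeta\,\bar\zeta^{-i}.
\]
The residues $\bar\zeta$ are distinct and $p$ is odd. By the Vandermonde
determinant, $s_1,\ldots,s_N$ cannot all vanish. Let $i\leq N$ be minimal with
$s_i\neq0$. Since $s_{pj}=s_j^p$ for all $j$, the index $i$ is prime to $p$.

The derivative $\bar U'$ vanishes at $t=0$ to order exactly $i-1$. Hence the
terms of $\bar U$ of degree less than $i$ form a $p$th power, and the
coefficient of $t^i$ is nonzero. Lifting to $\ZZ_p[\mu_k]$, we find a
polynomial $M$ with $M(0)=1$ and a unit $\beta$ such that
\[
     U(t)\equiv M(t)^p+\beta t^i\pmod{(p,\,t^{i+1})}.
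\]
We have $0<v(\tau^i)=ia/k<1$ and $\eta_0\equiv1\pmod p$. It follows that
\[
     v\Big(\frac{\eta_0^JU(\tau)}{M(\tau)^p}-1\Big)=\frac{ia}{k}.
\]
This number is not in $p\,\ZZ_{(p)}$, because $p\nmid ia$. The lemma now
follows from \eqref{powers}.
\Endproof

We combine the two lemmas with grafting.

\begin{prop} \label{mainprop}
Assume \eqref{assumption}, and let $T>0$ satisfy \eqref{depth}. Let
$\G\subset\T_n$ be a set of $g\geq2$ trees, all $T$-standard. Let $I$ be the
index in $W$ of the subgroup $W_0$ which fixes every element of $\G$. Put
$d=pk(m+n)$. Then there are at least
\[
      \frac{(g^p-g)^k}{d}
\]
trees with $d$ edges and valencies at most $\max(2m,n)$ whose orbit under $W$
has at least $p^{k/a-1}/(Id)$ elements.
\end{prop}

\proof
By Lemma \ref{remote}, we may graft elements of $\G$ onto $F$ at the points of
$X$. There are $(g^p-g)^k$ patterns $f:X\to\G$ which are nonconstant on every
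$X_\zeta$. By Proposition \ref{graftprop} (i), they give rise to at least
$(g^p-g)^k/d$ distinct trees. The valencies of these trees are as claimed.

Let $f$ be such a pattern and let $G\in\Gr(f)$. If $\sigma\in W$ acts
nontrivially on $X$, then it permutes some $X_\zeta$ cyclically, and so
$f\circ\sigma^{-1}\neq f$. By Lemma \ref{kummer}, the orbit of $f$ under $W_0$
therefore has at least $p^{k/a-1}/I$ elements.

By Proposition \ref{graftprop} (ii), we have
$\sigma(G)\in\Gr(f\circ\sigma^{-1})$ for $\sigma\in W_0$. A single tree
accounts for at most $d$ patterns. So $G$ has at least $p^{k/a-1}/(Id)$
conjugates under $W_0$.
\Endproof

{\bf Proof of Theorem \ref{thm1}:}
Take $p=m=5$, $n=2$ and $T=1$. Then $a=1$, and the right hand side of
\eqref{depth} is $5/2$. Let $\G$ consist of the two trees $z^2$ and $z^2+1$.
They are $T$-standard by Lemma \ref{criterion} (iii). They are defined over
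$\QQ$, so $I=1$. Since an orbit under $W$ is contained in an orbit under
$\Gal(\QQb/\QQ)$, the theorem follows from Proposition \ref{mainprop}.
\Endproof

The size of the $W$-orbit of a tree is the $p$-part of the ramification index
of its field of moduli, at the prime given by the embedding $\QQb\subset\CC_p$.
The same choice of $\G$ and $T$, with $m=2p$, therefore gives the following.

\begin{cor}
Let $p$ be an odd prime and let $k$ be prime to $p$. There is a tree with
$d=2p(p+1)k$ edges whose field of moduli has a prime above $p$ with wild
ramification index at least $p^{k-1}/d$.
\end{cor}

\section{Many trees with large orbits} \label{many}

To prove Theorem \ref{thm2}, we want $\G$ to have nearly $4^n$ elements while
$m$ is small compared to $n$. Lemma \ref{criterion} (iii) alone does not
suffice, because it requires $n<p\leq m$. We therefore construct $\G$ by a
preliminary round of grafting.

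\begin{prop} \label{supply}
Put $q=p-1$. Let $l\geq1$ be prime to $p$, and let $n=l(p+q^2)$. Then $n$ is
prime to $p$, and at least $|\T_q|^{ql}/n$ trees with $n$ edges are
$2$-standard.
\end{prop}

\proof
The first claim holds because $n\equiv l\pmod p$. Let
\[
     S(z)=\sum_{i=0}^{q}\binom{-p/q}{i}(z-1)^i,\qquad H_1(z)=z^pS(z)^q.
\]
As $S$ is the Taylor polynomial of $z^{-p/q}$ at $1$, the function $H_1-1$
vanishes at $z=1$ to order at least $q+1$. In the formula
\[
     H_1'=z^{p-1}S^{q-1}\,(pS+qzS')
\]
the last factor has degree at most $q$. So it is a constant multiple of
$(z-1)^q$. Hence $H_1$ is a Shabat polynomial; in the language of \cite{BWZ},
it has type $(p,q,\ldots,q,-p-q^2)$.

For $1\leq i\leq q$, the number $\binom{-p/q}{i}$ has valuation exactly $1$. So
$S\equiv1\pmod p$, and the leading coefficient of $S$ has valuation $1$. Choose
$\pi$ with $v(\pi)=1/(ql)$, and put $S_1(z)=S((z/\pi)^l)$. Then $S_1$ has
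integral coefficients, and
\[
     S_1\equiv1+\beta z^{ql}\pmod\m
\]
for some unit $\beta$. As $p\nmid ql$, the $ql$ roots of $S_1$ are units with
distinct residues. Since $H_1(0)=0$, the polynomial
\[
     H(z):=H_1((z/\pi)^l)=\pi^{-pl}z^{pl}S_1(z)^q
\]
is again a Shabat polynomial. Its degree is $n$.

The leading coefficient of $H$ has valuation $-p/q$. So does the first nonzero
Taylor coefficient of $H$ at any root of $S_1$. We have $1<p/q<2$. Lemma
\ref{criterion} (i) and (ii), with $\rho=0$, show that the roots of $S_1$ are
$1$-remote zeros of multiplicity $q$, and that $H$ is $2$-standard.

All trees with $q$ edges are $1$-standard, by Lemma \ref{criterion} (iii). We
graft them onto $H$ at the roots of $S_1$, in all $|\T_q|^{ql}$ patterns.
Proposition \ref{graftprop} (i) and (iii) give the result.
\Endproof

To control the monodromy we use a count. A tree is {\sl decomposable} if its
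Shabat polynomial is a composition of two polynomials of degree at least $2$.

\begin{lem} \label{decomposable}
For large $d$, at most $3^d$ trees with $d$ edges are decomposable.
\end{lem}

\proof
Let $F=F_1\circ F_2$, with degrees $r,s\geq2$ and $rs=d$. Then $F_1$ is a
Shabat polynomial, for which there are at most $4^r$ choices up to isomorphism.
The critical values of $F_2$ lie among the $r+1$ vertices of $F_1$.

Up to affine substitution, polynomials of degree $s$ with critical values in a
given set of $r+1$ points correspond to $(r+1)$-ary cacti with $s$ polygons
(\cite{LZ}, Chapter 1). The number of such cacti with a marked polygon is
$\frac{1}{rs+1}\binom{(r+1)s}{s}$, see \cite{BBLL}. So the pair $(r,s)$
contributes at most $4^r\binom{d+s}{s}$ trees.

If $r\leq\sqrt d$, this is at most $4^{\sqrt d}\,2^{3d/2}$. If $s\leq\sqrt d$,
it is at most $2^d(2d)^{\sqrt d}$. There are at most $d$ pairs $(r,s)$, and
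$2^{3/2}<3$.
\Endproof

{\bf Proof of Theorem \ref{thm2}:}
Choose real numbers $4-\epsilon<\theta<\theta'<4$. We choose the parameters in
the order $p$, $a$, $k$.

Let $\G$ be the set of $2$-standard trees with $n=l(p+q^2)$ edges, and let
$g=|\G|$. By Proposition \ref{supply},
\[
    \frac{\log g}{n}\geq\frac{q\log|\T_q|}{p+q^2}-\frac{\log n}{n}.
\]
By \eqref{catalan}, the right hand side tends to $\log4$ as $p\to\infty$,
uniformly in $l$. Fix $p$ such that $g\geq\theta'^{\,n}$ for every $l$ prime to
$p$.

Next let $a$ be a large integer prime to $p$, and put $m=p^a$. Let $l$ be the
largest integer prime to $p$ for which $n\leq am/2$. Then
\[
     am-\frac{np}{p-1}\geq\frac{am}{4}>2,
\]
so \eqref{depth} holds with $T=2$. Also $n\geq am/2-2(p+q^2)$, and hence
$m/n\to0$ as $a\to\infty$. We may therefore fix $a$ so large that
\[
     g^p-g\;\geq\;\tfrac12\,\theta'^{\,np}\;\geq\;\theta^{\,p(m+n)}.
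\]
Now $m$, $n$, $\G$ and the index $I$ of Proposition \ref{mainprop} are fixed.
Put $V=\max(2m,n)$, and choose $c$ with
\[
     1<c<p^{1/(ap(m+n))}.
\]

Given a large $d$, let $k$ be the largest integer prime to $p$ such that
$d':=pk(m+n)\leq d$. The difference $d-d'$ is bounded. Proposition
\ref{mainprop} provides at least $\theta^{d'}/d'$ trees $F$ with $d'$ edges and
valencies at most $V$ such that
\[
     o(F)\geq\frac{p^{k/a-1}}{Id'}\geq c^d.
\]
We have $\theta>4-\epsilon>3$. By Lemma \ref{decomposable}, at least
$(4-\epsilon)^d$ of these trees are indecomposable, once $d$ is large.

Finally, we use a theorem of M\"uller \cite{Mu}, which relies on the
classification of finite simple groups. It says that the monodromy group of an
indecomposable complex polynomial of degree greater than $31$ is alternating,
symmetric, or else cyclic or dihedral of prime degree. Since $d'$ is composite,
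only the first two cases occur here.
\Endproof

\end{document}
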